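\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\om}{\omega}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sq}{\mathcal{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bleq}{\leq_{\mathrm B}}
\newcommand{\beq}{\sim_{\mathrm B}}
\newcommand{\wleq}{\leq^{\mathrm w}_{\mathrm B}}
\newcommand{\tleq}{\leq_{\mathrm T}}
\newcommand{\ET}{E_{\infty\mathrm T}}
\newcommand{\sigtwo}{\ensuremath{\boldsymbol{\Sigma}^1_2}}
\newcommand{\pitwo}{\ensuremath{\boldsymbol{\Pi}^1_2}}
\newcommand{\pione}{\ensuremath{\boldsymbol{\Pi}^1_1}}
\newcommand{\sigone}{\ensuremath{\boldsymbol{\Sigma}^1_1}}
\newcommand{\set}[2]{\{#1 \mid #2\}}
\newcommand{\cn}[2]{#1{}^{\frown}#2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
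\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The complexity of universality]{The complexity of universality for countable Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the codes of universal countable Borel equivalence relations form a \sigtwo-complete set. The same is true of the weakly universal relations and of the universal treeable relations. More generally, lying above $F$ under Borel reducibility is a \sigtwo-complete property for every countable Borel equivalence relation $F$ to which the universal treeable relation is weakly reducible. The main tool is a family of affine actions of a free group on the two-dimensional torus, indexed by a real $y$, such that $y$ can be computed from the orbit of almost every value of any countable-to-one Borel homomorphism. As a consequence, no $\Delta^1_2$ real suffices as a parameter for the reductions which witness that arithmetical relations are universal.
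\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{\sc Introduction}

This article determines how hard it is to recognize that a countable Borel equivalence relation is universal. We first describe the problem, the earlier work and the plan of the solution. We then fix our terminology and list the classical theorems on which the proofs depend.

\subsection{The problem and its background}
Three of the non-smooth countable Borel equivalence relations serve as landmarks for Borel reducibility: the hyperfinite relation $E_0$, the universal treeable relation $\ET$ and the universal relation $E_\infty$; see \cite{djk,jkl} and the survey \cite{kechris_cber}. To say that a relation is bireducible with one of them is to assert that certain Borel functions exist, so it is a \sigtwo\ statement about a code of the relation. Such a bound need not be sharp. Smoothness also has a \sigtwo\ definition, but the Harrington--Kechris--Louveau dichotomy \cite{hkl} provides a simpler one.

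Adams and Kechris \cite{adams_kechris} showed that reducibility and bireducibility are \sigtwo-complete as properties of \emph{pairs} of countable Borel equivalence relations. Their theorem does not determine the complexity of the class of any of the three landmarks, and as far as we know all three cases have remained open. Here we are concerned with the upper two.\bigskip

\emph{What is the exact complexity of being a universal, or a universal treeable, countable Borel equivalence relation? Does either property have a description simpler than its definition?}\bigskip

Both properties are easily seen to be \sigone-hard: take one copy of the relation for each branch of a given tree. The method of \cite{adams_kechris} uses smooth disjoint unions of incomparable relations, arranged so that a reduction has to match their pieces in a Borel way. This mechanism is not available for $E_\infty$, because a smooth disjoint union is universal only when one of its pieces is, by a theorem of Marks, Slaman and Steel \cite{mss}. What is needed is a way to make a single piece universal exactly when a given tree is \emph{well-founded}.

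We will show that both properties are \sigtwo-complete, and that so is weak universality (Corollary \ref{cor:universal}). These are instances of Theorem \ref{thm:complete}, which applies to every relation that is weakly above $\ET$. In particular the failure of universality cannot always be certified by a real subject to a \pione\ condition, in the way that the failure of smoothness is certified by an embedding of $E_0$. The proofs are carried out in ZFC. We do not settle the case of $E_0$.

The construction is short. Given a relation $F$ and a tree $T$, we trivialize $F$ on every class that computes a branch of $T$. If $T$ is well-founded nothing changes. If $T$ has a branch, what survives avoids a cone of Turing degrees, and we have to prove that this destroys universality. A conclusion of this kind was derived by Thomas \cite{thomas} from Martin's conjecture, for weakly universal restrictions of Turing equivalence. We need an unconditional statement, which moreover applies to treeable relations.

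For this purpose we construct in Section \ref{sec:D} a treeable relation $D$ out of affine actions on the torus, one for each real $y$. In Section \ref{sec:recover} we prove that the values of any countable-to-one Borel homomorphism on the $y$th action have orbits which compute $y$. The homomorphism may have arbitrarily high Borel rank and may depend on an arbitrary parameter. However, outside a set of small measure, the way in which it transports the action is described by a finite table, and our actions are chosen so that the errors of the table can be corrected. Section \ref{sec:complexity} contains the complexity results and Section \ref{sec:questions} some questions.

Several ingredients have a history. The rigidity of the action of $\SL_2(\Z)$ on the torus underlies the work of Gaboriau and Popa \cite{gaboriau_popa} on orbit equivalence and that of Hjorth \cite{hjorth} and of Conley and Miller \cite{conley_miller} on treeable relations. We use no rigidity theorem, only the expansion properties of the matrices. Lemma \ref{lem:gap} is a standard kind of norm estimate for free families, cf.\ \cite{akemann_ostrand}, and Lemma \ref{lem:core} is the argument by which errors are confined in expander codes, cf.\ \cite{sipser_spielman}. The use of Martin's cone theorem to single out one piece of a smooth union follows \cite{mss}.

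\subsection{Terminology}
Our references for descriptive set theory are \cite{kechris_dst} and \cite{moschovakis}. We write $\C=2^\om$ for the Cantor space, $\N=\om^\om$ for the Baire space and $\F$ for the free group on generators $\gamma_1,\gamma_2,\dots$. The circle is $\T=\R/\Z$, and $\mu$ is the Lebesgue probability measure on $\T^2$. The norm $\|\cdot\|$ on $\R^2$ is the maximum norm.

\subsubsection*{Reductions}
A Borel equivalence relation on a standard Borel space is \emph{countable} if its classes are countable. A map $g$ is a \emph{homomorphism} from $E$ to $F$ if $x\,E\,x'$ implies $g(x)\,F\,g(x')$, and a \emph{reduction} if the converse holds as well. We write $E\bleq F$ if there is a Borel reduction, and $E\beq F$ if $E\bleq F$ and $F\bleq E$. We write $E\wleq F$, and say that $E$ is \emph{weakly reducible} to $F$, if there is a countable-to-one Borel homomorphism. Among countable relations $E\bleq F$ implies $E\wleq F$. Equality on $\C$ is denoted by $\Delta$.

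A countable Borel equivalence relation $F$ is \emph{universal} if $E\bleq F$ for all countable Borel equivalence relations $E$, and \emph{weakly universal} if $E\wleq F$ for all such $E$. It is \emph{treeable} if its classes are the connected components of an acyclic Borel graph, and \emph{universal treeable} if in addition every treeable relation is Borel reducible to it.

\subsubsection*{Turing degrees}
Turing reducibility is denoted by $\tleq$. The degree of $y\in\T$ is the degree of the binary expansion of its representative in $[0,1)$. An oracle computes $y$ exactly when it computes arbitrarily good rational approximations to $y$. A \emph{cone} in $\T$ is a set of the form $\set{y}{y_0\tleq y}$.

Suppose that $\F$ acts on $\C$ in a Borel way. The \emph{orbit code} of $x\in\C$ is
\[
\widehat{x}=(\gamma x)_{\gamma\in\F},
\]
regarded as a member of $\C$ through a recursive enumeration of the reduced words. The map $x\mapsto\widehat x$ is Borel. Points in the same orbit have Turing equivalent orbit codes, since these differ by a recursive permutation of the coordinates.

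\subsubsection*{Codes}
We fix a coding of the Borel subsets of $\C\times\C$ with the usual three properties. The codes form a \pione\ subset of $\N$. Membership in the coded set is defined, on codes, both by a \sigone\ and by a \pione\ relation. Finally, the sections $B_a$ of any Borel set $B\subseteq\N\times\C\times\C$ have codes which depend continuously on $a$. The $\boldsymbol{\Delta}^1_1$-codes of \cite[3H]{moschovakis} will do.

The codes of countable Borel equivalence relations on $\C$ form a \pione\ set. We call a class of such relations \emph{\sigtwo-complete} if the set of codes of its members is \sigtwo\ and every \sigtwo\ subset of $\N$ is a continuous preimage of this set.

\subsection{Classical theorems} We will use the following results.

\begin{theorem}[Well-known]\label{thm:known}
\leavevmode
\begin{enumerate}
\item \textup{(Lusin--Novikov, Lusin--Suslin; \cite[18.10, 15.2]{kechris_dst}.)} If $g:X\to X'$ is a countable-to-one Borel map between standard Borel spaces, there is a Borel $n:X\to\om$ such that $x\mapsto(g(x),n(x))$ is injective. An injective Borel map has Borel range and Borel inverse.
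\item \textup{(Feldman--Moore \cite{feldman_moore}.)} Every countable Borel equivalence relation is the orbit relation of a Borel action of $\F$.
\item \textup{(\cite{djk}, \cite[Section 3]{jkl}.)} The shift of the free group $\F_2$ on $2^{\F_2}$ induces a universal relation $E_\infty$. There is a universal treeable relation $\ET$. Free Borel actions of $\F$ induce treeable relations. A countable Borel equivalence relation which is Borel reducible to a treeable one is treeable.
\item \textup{(Martin \cite{martin_cone,martin_borel}.)} A Borel map $B:\T\to\C$ which is constant on each Turing degree is constant on a cone.
\item \textup{(\cite[4A]{moschovakis}.)} For every \sigtwo\ set $A\subseteq\N$ there is a continuous map $(a,b)\mapsto T(a,b)$ from $\N\times\C$ to the space of trees on $\om$ such that
\[
a\in A\iff(\exists b\in\C)[T(a,b)\text{ is well-founded}].
\]
If $A$ is $\Sigma^1_2$ the map can be taken to be recursive.
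\end{enumerate}
\end{theorem}

\section{\sc The relation $D$}\label{sec:D}

In this section we define the affine actions and prove that they have a uniform spectral gap. We then join them into a single treeable relation.

\subsection{A family of affine actions}
For every integer $j\geq1$ we put
\[
s_j=\begin{pmatrix}49j^2+1&7j\\ 7j&1\end{pmatrix}\in\SL_2(\Z)
\]
and we consider the cones
\begin{align*}
A_j&=\set{v\in\R^2\setminus\{0\}}{|7jv_1+v_2|\leq3|v_1|},\\
B_j&=\set{v\in\R^2\setminus\{0\}}{|v_1-7jv_2|\leq|v_2|}.
\end{align*}

\begin{lemma}\label{lem:matrices}
\leavevmode
\begin{enumerate}
\item The sets $A_1,B_1,A_2,B_2,\dots$ are pairwise disjoint.
\item If $v\neq0$ and $v\notin A_j$, then $s_jv\in B_j$ and $\|s_jv\|\geq2\|v\|$.
\item The matrices $s_1,s_2,\dots$ generate a free group freely.
\end{enumerate}
\end{lemma}

\begin{proof}
On $A_j$ we have $v_1\neq0$ and $v_2/v_1\in[-7j-3,-7j+3]$, and in particular $|v_2|\geq4|v_1|$. On $B_j$ we have $v_2\neq0$ and $v_1/v_2\in[7j-1,7j+1]$, and in particular $|v_1|\geq6|v_2|$. This gives (1).

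For (2) put $t=7jv_1+v_2$, so that $s_jv=(v_1+7jt,\,t)$. The hypothesis says that $|v_1|<|t|/3$, whence $s_jv\in B_j$. Moreover
\[
\|v\|\leq\Bigl(1+\frac{7j}{3}\Bigr)|t|\qquad\text{and}\qquad\|s_jv\|\geq\Bigl(7j-\frac13\Bigr)|t|,
\]
and the second coefficient is at least twice the first.

By (2), the matrix $s_j^{-1}$ sends every non-zero vector outside $B_j$ into $A_j$. The vector $(1,0)$ lies in none of the cones. By induction on length, a non-empty reduced word sends it into $B_j$ if its leftmost letter is $s_j$, and into $A_j$ if that letter is $s_j^{-1}$. So the word is not the identity.
\end{proof}

\begin{definition}\label{def:tau}
Let $N=800$. For $y\in\T$ and $1\leq j\leq N$ we define $\tau^y_j:\T^2\to\T^2$ by
\[
\tau^y_j(z)=\begin{cases}s_jz,&\text{if }j\leq400,\\ s_jz+(y,0),&\text{if }j>400.\end{cases}
\]
These are homeomorphisms which preserve $\mu$. For $f\in L^2(\mu)$ we put
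\[
P_yf=\frac1N\sum_{j=1}^Nf\circ\tau^y_j.
\]
\end{definition}

\begin{lemma}\label{lem:gap}
For every $y\in\T$ and every $f\in L^2(\mu)$ with mean zero,
\[
\|P_yf\|_2\leq\frac{2}{\sqrt N}\,\|f\|_2.
\]
Consequently a Borel map from $\T^2$ to $\C$ which is almost everywhere invariant under $\tau^y_1,\dots,\tau^y_N$ is almost everywhere constant.
\end{lemma}

\begin{proof}
Let $e_k(z)=\exp(2\pi i\,k\cdot z)$ for $k\in\Z^2$. Since $s_j$ is symmetric, $e_k\circ\tau^y_j$ is a scalar multiple of $e_{s_jk}$. Write $f=f_j+f_j'$, where $f_j$ is the part of the Fourier series of $f$ with frequencies in $A_j$. The $f_j$ are orthogonal projections of $f$ to pairwise orthogonal subspaces, so
\[
\Bigl\|\sum_jf_j\circ\tau^y_j\Bigr\|_2\leq\sum_j\|f_j\|_2\leq\sqrt N\,\|f\|_2.
\]
By Lemma \ref{lem:matrices} the frequencies of $f_j'\circ\tau^y_j$ lie in $B_j$. These functions are therefore pairwise orthogonal, and their sum also has norm at most $\sqrt N\,\|f\|_2$. This proves the estimate.

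For the last assertion apply the estimate to each coordinate of the given map, after subtracting its mean.
\end{proof}

We refer to the last assertion of the lemma as \emph{ergodicity}. The estimate itself shows that a small set can be avoided in a robust way.

\begin{lemma}\label{lem:core}
Let $y\in\T$ and let $M_0\subseteq\T^2$ be a Borel set with $\mu(M_0)\leq1/20$. There is a Borel set $G$, disjoint from $M_0$, such that $\mu(G)\geq9/10$ and for every $z\in G$ at least $640$ indices $j\leq N$ satisfy $\tau^y_j(z)\in G$.
\end{lemma}

\begin{proof}
For a Borel set $M$ let $M^*$ be the set of all $z$ such that $\tau^y_j(z)\in M$ for more than $160$ indices $j$. In other words $M^*=\set{z}{P_y1_M(z)>1/5}$. Suppose that $\mu(M)\leq1/10$ and let $f=1_M-\mu(M)$. Then $P_yf>1/10$ on $M^*$, so by Lemma \ref{lem:gap}
\[
\mu(M^*)\leq100\,\|P_yf\|_2^2\leq\frac{400}{N}\,\|f\|_2^2\leq\frac{\mu(M)}2.
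\]

Define $M_{n+1}=M_0\cup M_n^*$. By induction the sets $M_n$ increase and have measure at most $1/10$. Let $G$ be the complement of their union. If more than $160$ indices $j$ satisfy $\tau^y_j(z)\notin G$, then all these points lie in a single $M_n$. Hence $z\in M_{n+1}$, and so $z\notin G$.
\end{proof}

\subsection{Joining the actions}
So far $y$ is an invariant of our transformations. We use the remaining matrices to connect Turing equivalent values of $y$ without creating cycles.

\begin{definition}\label{def:D}
By Theorem \ref{thm:known}-(2) we fix Borel bijections $\varphi_j:\T\to\T$, for $j>N$, such that the union of their graphs is Turing equivalence on $\T$. We let $\F$ act on $\T\times\T^2$ by
\[
\gamma_j(y,z)=\begin{cases}(y,\tau^y_j(z)),&\text{if }j\leq N,\\ (\varphi_j(y),s_jz),&\text{if }j>N.\end{cases}
\]
Let $Y$ be the invariant Borel set of points with trivial stabilizer, and let $D$ be the orbit equivalence relation on $Y$.
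\end{definition}

\begin{lemma}\label{lem:D}
\leavevmode
\begin{enumerate}
\item The relation $D$ is treeable.
\item For every $y\in\T$ the section $Y_y=\set{z}{(y,z)\in Y}$ is conull.
\item If $\beta:Y\to\C$ is Borel and $D$-invariant, there is $b\in\C$ such that for all $y$ in some cone we have $\beta(y,z)=b$ for almost every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The action on $Y$ is free, which gives (1).

For (2) fix $y$ and $\gamma\neq1$. The second coordinate of $\gamma(y,z)$ has the form $sz+c$. Here $c$ does not depend on $z$, and $s$ is the matrix obtained from the word $\gamma$ by replacing each $\gamma_j$ with $s_j$. By Lemma \ref{lem:matrices}-(3) the matrix $s$ is not the identity. So the solutions of $sz+c=z$, if there are any, form a coset of a proper closed subgroup of $\T^2$, which is null. There are only countably many $\gamma$, and (2) follows.

For (3), ergodicity shows that for each $y$ the map $z\mapsto\beta(y,z)$ has an almost sure value $B(y)$. The map $B$ is Borel, because the measure of the sections of a Borel set is a Borel function. For $j>N$ the generator $\gamma_j$ maps $\{y\}\times\T^2$ onto $\{\varphi_j(y)\}\times\T^2$ and preserves the measure, so $B(\varphi_j(y))=B(y)$. Thus $B$ is constant on Turing degrees, and Theorem \ref{thm:known}-(4) applies.
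\end{proof}

\section{\sc Recovering the parameter}\label{sec:recover}

We now show that $y$ can be computed from a coarse and partly false description of a single orbit of the maps $\tau^y_j$. We then extract such a description from the values of a homomorphism.

\subsection{Thick trees and patterns}
Let $\mathcal W$ be the set of finite sequences from $\{1,\dots,N\}$. For $w\in\mathcal W$ we define $\tau^y_w$ by $\tau^y_\emptyset=\mathrm{id}$ and $\tau^y_{\cn{w}{j}}=\tau^y_j\circ\tau^y_w$.

Fix an integer $L>2$ such that $\|s_jv\|<(L/2)\|v\|$ for all $v\neq0$ and all $j\leq400$. Let $\Sq$ be the finite set of closed squares into which the grid of mesh $1/L$ divides $\T^2$.

\begin{definition}\label{def:pattern}
A non-empty tree $W\subseteq\mathcal W$ is \emph{thick} if each of its members has at least $640$ immediate successors in $W$. A \emph{pattern} is a function $p:\mathcal W\to\Sq$. A pair $(y,z)\in\T\times\T^2$ \emph{fits} the pattern $p$ if there is a thick tree $W$ such that
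\[
\tau^y_w(z)\in p(w)\qquad\text{for all }w\in W.
\]
\end{definition}

Nothing is required of $p$ outside $W$, and $p$ carries no indication of which nodes belong to $W$.

\begin{lemma}\label{lem:unique}
At most one pair fits a given pattern.
\end{lemma}

\begin{proof}
Suppose that $(y,z)$ and $(y',z')$ fit $p$, with witnesses $W$ and $W'$. Every member $w$ of the tree $V=W\cap W'$ has at least $480$ immediate successors $\cn{w}{j}$ in $V$. So at least $80$ of them have $j\leq400$, and at least $80$ have $j>400$.

For $w\in V$ the points $\tau^y_w(z)$ and $\tau^{y'}_w(z')$ lie in the same square. Hence their difference has a unique representative $v_w\in\R^2$ with $\|v_w\|\leq1/L$.

\emph{Claim.} We have $v_w=0$ for all $w\in V$.

\emph{Proof of the Claim.} Suppose that $v_w\neq0$. This vector lies in at most one of the cones $A_j$, so there is $j\leq400$ with $\cn{w}{j}\in V$ and $v_w\notin A_j$. For this $j$ both $\tau^y_j$ and $\tau^{y'}_j$ are given by the matrix $s_j$, and so $v_{\cn{w}{j}}-s_jv_w\in\Z^2$. Both $v_{\cn{w}{j}}$ and $s_jv_w$ have norm less than $1/2$, hence they are equal. By Lemma \ref{lem:matrices}-(2) we get $\|v_{\cn{w}{j}}\|\geq2\|v_w\|$. Repeating this step produces members $u$ of $V$ with $\|v_u\|$ arbitrarily large, which is impossible. The Claim is proved.

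Taking $w=\emptyset$ we obtain $z=z'$. Now choose $j>400$ such that the one-term sequence $(j)$ is in $V$. Then
\[
0=\tau^y_j(z)-\tau^{y'}_j(z)=(y-y',0)
\]
in $\T^2$, and so $y=y'$.
\end{proof}

\begin{lemma}\label{lem:compute}
If $(y,z)$ fits the pattern $p$, then $y\tleq p$.
\end{lemma}

\begin{proof}
Call a non-empty tree $W\subseteq\mathcal W$ \emph{$n$-thick} if its members have length at most $n$ and those of length less than $n$ have at least $640$ immediate successors in $W$. Let $K_n$ be the set of all $(y',z')$ for which there is an $n$-thick tree $W$ with $\tau^{y'}_w(z')\in p(w)$ for all $w\in W$.

There are finitely many $n$-thick trees, so the $K_n$ are compact. They decrease, and they all contain $(y,z)$. By K\"onig's Lemma every member of their intersection fits $p$. By Lemma \ref{lem:unique} the intersection is therefore $\{(y,z)\}$, and so the diameters of the $K_n$ tend to $0$.

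Each map $(y',z')\mapsto\tau^{y'}_w(z')$ is a homomorphism $\T^3\to\T^2$ given by an integer matrix, which can be computed from $w$. Hence the preimage of $K_n$ in $[0,1]^3$ is a finite union of rational polytopes, which can be computed from $n$ and $p$. Given $k$, we search with oracle $p$ for an $n$ and a rational arc of length $2^{-k}$ containing the projection of $K_n$ to the first coordinate. The search terminates, and the arc which it finds contains $y$.
\end{proof}

\subsection{The values of a homomorphism}
The next theorem is the main step of the article. Its conclusion does not involve any code for the map $g$.

\begin{theorem}\label{thm:recover}
Let $F$ be the orbit relation of a Borel action of $\F$ on $\C$. Let $y\in\T$, and let $Z\subseteq\T^2$ be a conull Borel set which is invariant under $\tau^y_1,\dots,\tau^y_N$. Suppose that $g:Z\to\C$ is Borel and countable-to-one, and that
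\[
g(\tau^y_j(z))\;F\;g(z)\qquad\text{for all }z\in Z\text{ and }j\leq N.
\]
Then $y\tleq\widehat{g(z)}$ for almost every $z\in Z$.
\end{theorem}

\begin{proof}
We drop the superscript $y$. By Theorem \ref{thm:known}-(1) there is an injective Borel map $h:Z\to\C\times\om$ whose first coordinate is $g$. Consider the countable set
\[
I=\Sq\times(\F\times\om)^N,
\]
whose members we call \emph{instructions}. An instruction $(Q,(\delta_j,k_j)_{j\leq N})$ is \emph{correct at} $z\in Z$ if
\[
z\in Q\qquad\text{and}\qquad h(\tau_j(z))=(\delta_j\,g(z),\,k_j)\quad\text{for all }j\leq N.
\]
By the hypothesis on $g$, some instruction is correct at each $z\in Z$. Taking the first one in a fixed enumeration of $I$ gives a Borel map $Z\to I$. Since $h$ is injective, this map has the form $\iota\circ h$ for a Borel map $\iota:\C\times\om\to I$.

We approximate $\iota$ by a finite table. Let $\nu$ be the image of $\mu$ under $h$. Let $\mathcal A_m$ be the finite algebra of those subsets of $\C\times\om$ in which membership of $(x,k)$ depends only on $x\upharpoonright m$ and $\min(k,m)$. These algebras increase and their union generates the Borel sets. Finitely many level sets of $\iota$ carry all but an arbitrarily small part of $\nu$, and each of them can be approximated in measure by members of $\bigcup_m\mathcal A_m$. Hence there are $m$ and an $\mathcal A_m$-measurable map $\kappa:\C\times\om\to I$ such that
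\[
\nu(\set{(x,k)}{\kappa(x,k)\neq\iota(x,k)})\leq1/20.
\]
The map $\kappa$ is specified by a finite amount of data, so it is recursive.

Let $M_0$ consist of the points outside $Z$ together with those $z\in Z$ at which the instruction $\kappa(h(z))$ is not correct. Then $\mu(M_0)\leq1/20$. Let $G$ be the set given by Lemma \ref{lem:core}, and fix $z\in G$.

We now follow the instructions of $\kappa$, whether or not they are correct. By recursion on $w\in\mathcal W$ we define $(x_w,n_w)\in\C\times\om$ and $p(w)\in\Sq$. Put $(x_\emptyset,n_\emptyset)=h(z)$. If $\kappa(x_w,n_w)=(Q,(\delta_j,k_j)_{j\leq N})$, put
\[
p(w)=Q\qquad\text{and}\qquad(x_{\cn{w}{j}},n_{\cn{w}{j}})=(\delta_jx_w,\,k_j).
\]
Each $x_w$ is obtained by applying to $g(z)$ an element of $\F$ which is computed in the course of the recursion. So the first $m$ digits of $x_w$ can be read from the orbit code of $g(z)$. It follows that
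\begin{equation}\label{eq:pattern}
p\tleq\widehat{g(z)}.
\end{equation}

\emph{Claim.} The pair $(y,z)$ fits $p$.

\emph{Proof of the Claim.} Let $W$ be the tree of all $w\in\mathcal W$ such that $\tau_u(z)\in G$ for every initial segment $u$ of $w$, including $w$ itself. It is thick by the choice of $G$. We show by induction on $w\in W$ that
\[
(x_w,n_w)=h(\tau_w(z))\qquad\text{and}\qquad\tau_w(z)\in p(w).
\]
The first statement holds for $w=\emptyset$. Suppose that it holds for some $w\in W$. Since $\tau_w(z)\notin M_0$, the instruction $\kappa(x_w,n_w)$ is correct at $\tau_w(z)$. This gives the second statement for $w$, and the first statement for every $\cn{w}{j}$. The Claim is proved.

From the Claim, Lemma \ref{lem:compute} and \eqref{eq:pattern} we obtain $y\tleq\widehat{g(z)}$ for all $z\in G$. Finally, the set of those $z\in Z$ which satisfy $y\tleq\widehat{g(z)}$ is Borel. It is invariant under the maps $\tau_j$, because the degree of an orbit code depends only on the orbit. It has positive measure, so it is conull by ergodicity.
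\end{proof}

\section{\sc The complexity of universality}\label{sec:complexity}

We apply Theorem \ref{thm:recover} to the relations which were described in the Introduction.

\subsection{The relations $E_a$}
Let $F$ be a countable Borel equivalence relation on $\C$, and fix a Borel action of $\F$ which induces it. Let $A\subseteq\N$ be \sigtwo, and fix trees $T(a,b)$ for $A$ as in Theorem \ref{thm:known}-(5).

\begin{definition}\label{def:Ea}
For a tree $T$ on $\om$ we put
\[
X_T=\set{x\in\C}{\text{no infinite branch of }T\text{ is recursive in }\widehat x}.
\]
For $a\in\N$ we define the relation $E_a$ on $\C\times\C$ by
\[
(b,x)\,E_a\,(b',x')\iff b=b'\ \&\ \bigl[x=x'\ \vee\ (x\in X_{T(a,b)}\ \&\ x\,F\,x')\bigr].
\]
\end{definition}

The condition $x\in X_T$ is arithmetical in $\widehat x$ and $T$, and each $X_T$ is $F$-invariant. So every $E_a$ is a countable Borel equivalence relation, and the displayed condition is Borel in all of its variables, including $a$. After identifying $\C\times\C$ with $\C$ we can therefore choose a code for $E_a$ which depends continuously on $a$.

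\begin{theorem}\label{thm:family}
For every $a\in\N$ the following hold.
\begin{enumerate}
\item $E_a\bleq F\times\Delta$.
\item If $a\in A$, then $F\bleq E_a$.
\item If $a\notin A$, then $D$ is not weakly reducible to $E_a$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) regard $\Delta$ as equality on $\C\sqcup(\C\times\C)$. Send $(b,x)$ to $(x,b)$ if $x\in X_{T(a,b)}$, and to $(x,(b,x))$ otherwise. This is a Borel reduction.

For (2) choose $b$ such that $T(a,b)$ is well-founded. Then $X_{T(a,b)}=\C$, and $x\mapsto(b,x)$ reduces $F$ to $E_a$.

For (3) let $a\notin A$, and suppose towards a contradiction that
\[
(\beta,f):Y\to\C\times\C
\]
is a countable-to-one Borel homomorphism from $D$ to $E_a$. Then $\beta$ is $D$-invariant and $f$ is a homomorphism from $D$ to $F$. By Lemma \ref{lem:D}-(3) there is $b\in\C$ such that for all $y$ in some cone we have $\beta(y,z)=b$ for almost every $z$.

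Since $a\notin A$, the tree $T=T(a,b)$ has an infinite branch $\alpha$. Choose $y$ in the cone with $\alpha\tleq y$, and put
\[
Z=\set{z\in Y_y}{\beta(y,z)=b},\qquad g(z)=f(y,z)\quad\text{for }z\in Z.
\]
The set $Z$ is Borel, conull and invariant under the maps $\tau^y_j$. The map $g$ is countable-to-one, because $\beta(y,\cdot)$ is constant on $Z$. So Theorem \ref{thm:recover} applies, and for almost every $z\in Z$ we have
\[
\alpha\tleq y\tleq\widehat{g(z)}.
\]
For such $z$ the point $g(z)$ is not in $X_T$, and hence the $E_a$-class of $(b,g(z))$ is a singleton. It follows that $g(\tau^y_j(z))=g(z)$ for all $j\leq N$ and almost every $z$. By ergodicity $g$ is constant on a conull set. This is impossible for a countable-to-one map.
\end{proof}

\subsection{Completeness}
We can now prove the results which were announced in the Introduction.

\begin{theorem}\label{thm:complete}
Let $F$ be a countable Borel equivalence relation with $\ET\wleq F$, or more generally with $D\wleq F$. Then the classes
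\[
\set{E}{F\bleq E}\qquad\text{and}\qquad\set{E}{F\wleq E}
\]
of countable Borel equivalence relations are \sigtwo-complete. If moreover $F\times\Delta\bleq F$, then the class $\set{E}{E\beq F}$ is \sigtwo-complete as well.
\end{theorem}

\begin{proof}
Since $D$ is treeable, $\ET\wleq F$ implies $D\wleq F$. The latter implies that the underlying space of $F$ is uncountable, so we may assume that it is $\C$.

To be a code of a Borel reduction between two coded relations is a \pione\ condition. The same is true of being a code of a pair $(g,n)$ of Borel maps, with $n$ taking values in $\om$, such that $g$ is a homomorphism and $(g,n)$ is injective. By Theorem \ref{thm:known}-(1) such a pair exists exactly when there is a countable-to-one Borel homomorphism. Hence all three classes are \sigtwo.

Let $A\subseteq\N$ be \sigtwo, and consider the relations $E_a$ built from $F$ and $A$. We apply Theorem \ref{thm:family}. If $a\in A$, then $F\bleq E_a$. Under the additional hypothesis we also have $E_a\bleq F\times\Delta\bleq F$. If $a\notin A$, then $F\wleq E_a$ fails, since it would give $D\wleq E_a$. So the continuous map which sends $a$ to a code of $E_a$ reduces $A$ to each of the classes in question.
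\end{proof}

\begin{corollary}\label{cor:universal}
Each of the following classes of countable Borel equivalence relations is \sigtwo-complete, and in particular is not \pitwo:
\begin{enumerate}
\item the universal relations;
\item the weakly universal relations;
\item the universal treeable relations.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two classes are $\set{E}{E_\infty\bleq E}$ and $\set{E}{E_\infty\wleq E}$. The third is $\set{E}{E\beq\ET}$, by Theorem \ref{thm:known}-(3). The relation $\ET\times\Delta$ is treeable and therefore Borel reducible to $\ET$. Now apply Theorem \ref{thm:complete}.
\end{proof}

In case (3) all the relations $E_a$ are treeable, by Theorem \ref{thm:family}-(1). So the hardness comes entirely from universality, and not from any difficulty in recognizing treeability.

The theorem also applies to the relations which are universal among the free Borel actions of a fixed group.

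\begin{corollary}\label{cor:free}
Let $\Gamma$ be a countable group with a non-abelian free subgroup, and let $F$ be the orbit relation on the free part of the shift of $\Gamma$ on $\C^\Gamma$. Then $\set{E}{E\beq F}$ is \sigtwo-complete.
\end{corollary}

\begin{proof}
We may regard $\F$ as a subgroup of $\Gamma$, and $Y$ as a Borel subset of $\C$ which omits some point $*$. For $u\in Y$ define $f_u\in\C^\Gamma$ by $f_u(\gamma)=\gamma^{-1}u$ if $\gamma\in\F$, and $f_u(\gamma)=*$ otherwise. The map $u\mapsto f_u$ is Borel, injective and $\F$-equivariant. An element $\delta\in\Gamma$ which fixes $f_u$ satisfies $\delta\F=\F$. So it belongs to $\F$ and fixes $u$, and hence $\delta=1$. Therefore $D\wleq F$.

Identifying $\C\times\C$ with $\C$, the map which sends $(f,b)$ to the function $\gamma\mapsto(f(\gamma),b)$ reduces $F\times\Delta$ to $F$. Thus Theorem \ref{thm:complete} applies.
\end{proof}

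\subsection{Parameters}
Fokina, Friedman and T\"ornquist \cite{fft} showed that the embeddings in the dichotomies of Silver and of Harrington--Kechris--Louveau need not be $\Delta^1_1$ for a $\Delta^1_1$ relation, but can always be chosen $\Delta^1_1$ in Kleene's $O$. For universality no parameter of this kind is enough.

\begin{corollary}\label{cor:parameters}
For every $\Delta^1_2$ real $\varepsilon$ there is an arithmetical countable equivalence relation $E$ which is universal, although no $\Delta^1_1(\varepsilon)$-recursive function reduces $E_\infty$ to $E$.
\end{corollary}

\begin{proof}
Take $F=E_\infty$, with $2^{\F_2}$ identified recursively with $\C$. Let $\gamma_1,\gamma_2$ act as the generators of $\F_2$ and let the other $\gamma_j$ act trivially. Then $x\mapsto\widehat x$ is recursive. Let $A\subseteq\om$ be $\Sigma^1_2$ and not $\Pi^1_2$, where we identify natural numbers with constant sequences, and choose the trees $T(n,b)$ recursively. The relations $E_n$ are then arithmetical uniformly in $n$. By Theorem \ref{thm:family}, $E_n$ is universal exactly when $n\in A$.

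The total $\Delta^1_1(\varepsilon)$-recursive functions from $\C$ to $\C\times\C$ have a $\Pi^1_1(\varepsilon)$ set of indices, on which evaluation is uniformly $\Delta^1_1(\varepsilon)$; cf.\ \cite[4D]{moschovakis}. So the set
\[
A'=\set{n}{\text{some }\Delta^1_1(\varepsilon)\text{-recursive function reduces }E_\infty\text{ to }E_n}
\]
is $\Pi^1_1(\varepsilon)$. As $\varepsilon$ is $\Delta^1_2$, the set $A'$ is $\Delta^1_2$, and hence $A'\neq A$. Clearly $A'\subseteq A$. We take $E=E_n$ for any $n\in A\setminus A'$.
\end{proof}

\section{\sc Questions}\label{sec:questions}

We end with three problems which our method leaves open.

\subsection{Smaller relations}
For $F=E_0$ the class $\set{E}{F\bleq E}$ consists of the non-smooth relations, and it is \sigone\ relative to the set of codes by \cite{hkl}. So some hypothesis on $F$ is needed in Theorem \ref{thm:complete}. Our proof uses the actions for a whole cone of parameters $y$, and it does not apply to a single one.

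\begin{question}
Is $\set{E}{F\bleq E}$ a \sigtwo-complete class when $F$ is the orbit relation of $\SL_2(\Z)$ on $\T^2$? Is it \sigtwo-complete for every $F$ which is not hyperfinite?
\end{question}

The class of $E_0$ itself is the subject of a long-standing problem, which is closely related to the question of effective hyperfiniteness raised in \cite{djk}. Theorem \ref{thm:recover} depends on a spectral gap, which is not available for hyperfinite relations.

\begin{question}
Is the class of hyperfinite relations \sigtwo-complete?
\end{question}

\subsection{Compact models}
The sets $X_T$ need not be closed, and passing to their closures may restore universality. So our argument does not apply to the space of subshifts.

\begin{question}
What is the complexity of the set of closed invariant subsets of $2^{\F_2}$ on which the shift induces a universal relation?
\end{question}

\end{document}
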